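\documentclass[10pt]{article}
\usepackage[letterpaper,margin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}
\newtheorem{facts}[proposition]{Facts}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\DeclareMathOperator{\trdeg}{trdeg}

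\title{On the gluing of trace functions over a single finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known ways of gluing $\ell$-adic sheaves from curves require exact information over all extensions of a finite field. We prove a gluing theorem which uses one field only. If a bounded function on $X(\mathbb{F}_q)$ correlates with many members of a sufficiently mobile algebraic family of sheaves on subvarieties, then most of these members share a constituent with a sheaf on $X$, of complexity independent of $q$, which correlates with the function. The exponent in our bound for the exceptional set is optimal up to a factor depending on $\dim X$. The theorem applies to Legendre symbols, Kloosterman sums and wildly ramified Galois covers on complete intersection curves.
\end{abstract}

\tableofcontents

\section{Introduction}

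The method of building covers of a variety out of covers of its curves is due to G\"otz Wiesend (\cite{Wi}). Vladimir Drinfeld turned it into a gluing theorem for $\ell$-adic sheaves (\cite[2.5]{Dr}). On a smooth variety over a finite field, lisse sheaves given on all curves, with matching Frobenius polynomials, come from one lisse sheaf as soon as they become tame on a common cover. Pierre Deligne asked whether a bound on the Swan conductors is enough (\cite[2.3]{EK}), and Moritz Kerz and Shuji Saito proved this in rank one and odd characteristic (\cite{KS}).

These theorems need the Frobenius data at closed points of every degree, with no errors. In analytic number theory a sheaf is usually seen through a single function on $X(\mathbb{F}_q)$, often with $q$ prime. \'Etienne Fouvry, Emmanuel Kowalski and Philippe Michel (\cite{FKM}) draw attention to the problem of understanding which functions decompose well into such trace functions. For polynomials in place of trace functions there is a local answer: the low-degree tests of Arora--Sudan (\cite{AS}) and Raz--Safra (\cite{RS}) detect agreement with a polynomial on lines or planes. We are concerned with the corresponding problem for sheaves, which we formulate as follows.

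\begin{question}\label{question}
Let $f$ be a bounded function on $X(\mathbb{F}_q)$. Suppose that on many curves $Y$ it correlates with the trace function of a sheaf $\cK_Y$. Does $f$ correlate with a sheaf on $X$ whose complexity is bounded independently of $q$? Do the $\cK_Y$ come from such sheaves?
\end{question}

We know of no earlier result of this kind, even for tame sheaves of rank one. Suppose for instance that $f:\mathbb{F}_p^2\to\{\pm1\}$ agrees, at most points of each smooth curve $Y$ of degree $d$, with the Legendre symbol of a rational function $\varphi_Y$ of degree at most $\delta$. The function $\varphi_Y$ has up to $2\delta+1$ moduli, and nothing forces them to depend algebraically on $Y$. Wild covers have moduli even when the branch points are known.

We answer Question \ref{question} for sheaves that move in an algebraic family, when the number of their moduli is at most a fixed fraction of the mobility of the curves. The statement needs some terminology. Let $k=\mathbb{F}_q$, and let $X$ be a smooth geometrically irreducible variety of dimension $n\geq2$ over $k$. Inner products are normalised as in the Conventions.

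\begin{definition}[test family]\label{def-family}
A \underline{test family} on $X$ consists of a variety $B$, a subvariety $Z\subseteq B\times X$ whose fibres $Y_b$ $(b\in B)$ are geometrically irreducible of a fixed dimension $e$ with $0<e<n$, and a lisse sheaf $\cK$ on $Z$, pointwise pure of weight $0$. We write $\cK_b=\cK|_{Y_b}$.

Its \underline{confinement dimension} $\beta$ is the largest dimension of a set
\[\{b\in B_\Omega: Y_b\subseteq X'\},\]
where $\Omega$ is a field over $k$ and $X'\subsetneq X_\Omega$ is closed. We call $\dim B-\beta$ its \underline{mobility}.
\end{definition}

\begin{definition}[linked sheaves]
A \underline{global sheaf} is a geometrically irreducible lisse sheaf $\cH$, pure of weight $0$, on a dense open $U\subseteq X$. It is \underline{linked} with a lisse sheaf $\cK$ on a geometrically irreducible $Y\subseteq X$ if $U$ meets $Y$, and $\cH$ and $\cK$ have a common geometric constituent on the smooth locus of $Y\cap U$. For a function $f$ on $X(k)$ put
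\[\mu_C(f;\cK)=\sup_{\cH}|\langle f,t_\cH\rangle_X|,\]
where $\cH$ runs over the global sheaves linked with $\cK$ such that $U$ and $\cH$ have complexity at most $C$. An empty supremum is $0$.
\end{definition}

\begin{theorem}[\S\ref{sec-proof}]\label{main}
Given positive integers $c,D,m$, there is a constant $C$ with the following property. Let $(B,Z,\cK)$ be a test family on $X$ over any finite field $k$, with $X,B,Z,\cK$ of complexity at most $c$. Assume
\[D\geq\dim B,\qquad D>\beta+24n^2m.\]
Then for every $f:X(k)\to\mathbb{C}$ with $|f|\leq1$, all but at most $q^{D-m}$ points $b\in B(k)$ satisfy
\begin{equation}\label{eq-main}
|\langle f,t_{\cK_b}\rangle_{Y_b}|\leq C\big(\mu_C(f;\cK_b)+q^{-1/(32n)}\big).
\end{equation}
If $\cK$ is a summand of $\pi_*\Ql$, with $\pi$ finite \'etale of degree at most $c$, the supremum may be restricted to global sheaves whose monodromy group has order at most $C$.
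\end{theorem}

\begin{remark}
Take $D=\dim B$. The exceptional set then has density at most $q^{-m}$, where $m$ is about the mobility divided by $24n^2$. In general $m$ cannot exceed the mobility. Indeed, suppose that $\beta$ is attained by a geometrically irreducible subfamily and a closed set $X'$, both defined over $k$ and of bounded complexity. Let $\cK$ be constant and let $f$ be the indicator function of $X'$. Then $\mu_C\ll q^{-1}$, while the left side of \eqref{eq-main} is $1+o(1)$ for $\gg q^\beta$ points $b$.
\end{remark}

Our main application is to curves in $X=\mathbb{A}^n$. For $d\geq2$, let $\cC$ be the variety of tuples $\bg=(g_1,\dots,g_{n-1})$ of polynomials of degree at most $d$ which define a smooth complete intersection curve $\overline{Y}_\bg\subseteq\mathbb{P}^n$ of multidegree $(d,\dots,d)$. Its affine part is denoted by $Y_\bg$.

\begin{definition}[admissible sheaves]\label{def-adm}
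Fix an integer $\delta\geq1$ and one of the following two kinds of data. They determine the \underline{admissible sheaves} on dense opens of $Y=Y_\bg$.\\
(A) A finite group $G$. The admissible sheaves are those attached to an irreducible representation of $G$ and a $G$-torsor over $k(Y)$ whose discriminant on $\overline{Y}$ has degree at most $\delta$. Wild ramification is allowed.\\
(B) A lisse sheaf $\cK_0$, pure of weight $0$, on a dense open of $\mathbb{A}^1$, such as a Kummer, Artin--Schreier or Kloosterman sheaf. The admissible sheaves are the $\varphi^*\cK_0$, for $\varphi\in k(Y)$ nonconstant of degree at most $\delta$.
\end{definition}

\begin{theorem}[\S\ref{sec-param}]\label{curves}
Assume $121n^2\delta\leq\binom{n+d}{n}$. There is a constant $C$, depending only on $n$, $d$, and on $|G|$ or the complexity of $\cK_0$, such that the following holds for every $f:k^n\to\mathbb{C}$ with $|f|\leq1$. For all but at most $q^{\dim\cC-\delta}$ points $\bg\in\cC(k)$, every admissible sheaf $\cK$ on $Y_\bg$ satisfies
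\[|\langle f,t_\cK\rangle_{Y_\bg}|\leq C\big(\mu_C(f;\cK)+q^{-1/(32n)}\big).\]
In case (A), global sheaves with monodromy group of order at most $C$ suffice.
\end{theorem}

It follows that a function which is close to a trace function on many curves is essentially as close to a short combination of trace functions on the whole space.

\begin{corollary}[\S\ref{sec-recover}]\label{glue}
Keep the assumptions of Theorem \ref{curves}, and let $\varepsilon\in[0,1]$, $\tau\in(0,1]$. Suppose that for at least $q^{\dim\cC-1/2}$ points $\bg\in\cC(k)$ there are an admissible $\cK$ and a scalar $\alpha$, $|\alpha|\leq1$, with $\|f-\alpha t_\cK\|_{Y_\bg}\leq\varepsilon$. If $q$ is large in terms of $C$ and $\tau$, there is a linear combination $f_0$ of $O(\tau^{-4})$ trace functions of global sheaves of complexity at most $C$ such that $\|f-f_0\|_X\leq\varepsilon+\tau$.
\end{corollary}

\begin{remark}
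(i) The bound on $\delta$ has the order $d^n$ of the genus. The restriction of a fixed rational function, or of a fixed cover of an open of $\mathbb{A}^n$, needs only $\delta=O(d^{n-1})$ (see \cite[\S3.3]{EK} for covers). So these restrictions are admissible once $d$ is large.\\
(ii) Two cases of Question \ref{question} are not settled here: curves of small degree, such as lines, and arbitrary sheaves with infinite monodromy which are not given in an algebraic family.
\end{remark}

The proof of Theorem \ref{main} goes as follows. Suppose that \eqref{eq-main} fails on a large set $A$. We pass to a subvariety $W\subseteq B$ in which $A$ does not concentrate on smaller subvarieties, an idea familiar from the theory of coarse dimension (\cite{Hr}). The operator sending $f$ to its correlations with the members of $W$ becomes small once finitely many global trace functions are projected away. This step is close to Tao's algebraic regularity lemma (\cite{Ta}). The Cauchy--Schwarz inequality then removes $f$, and H\"older's inequality, used as in Karatsuba's bound for double character sums (\cite{Ka}), leads to a complete sum indexed by $W^j$ which must be large on average over $A^j$. Mobility shows that its average over all of $W^j(k)$ gains a fixed power of $q$ from each of the $j$ variables. To pass from $W^j(k)$ to $A^j$ we use Junyan Xu's idea that moments of a family of sums control its stratification (\cite{Xu}; see also \cite{KMS,FKMS}). For covers, the further input is that a local extension is determined by a finite jet of its equation, of order bounded by the discriminant. This leaves at most $3\delta$ moduli.

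\subsection*{Conventions}

We fix a prime $\ell$ not dividing $q$ and an isomorphism $\Ql\cong\mathbb{C}$, with respect to which weights are taken. Sheaves are constructible $\Ql$-sheaves. The extension of $k$ of degree $\nu$ is $k_\nu$, and $Q=q^\nu$. The trace function $t_\cF$ of a sheaf is extended by zero outside its domain.

A variety is a reduced locally closed subscheme of an affine space over $k$. It has complexity at most $c$ if the ambient dimension, and the number and degrees of the polynomials describing it, are at most $c$. The complexity of a sheaf is that of \cite{Sa}; a bound for it is understood to include a bound for its domain. An object is \emph{bounded} if its complexity is bounded in terms of the data fixed in the statement at hand, independently of $k$ and $\nu$. The constants implied by $\ll$ and $O$ are bounded in the same sense. Images, fibres, smooth loci and loci of given fibre dimension are bounded when their sources are, by constructibility over $\mathbb{Z}$. A bounded variety $V$ has $|V(k_\nu)|\ll Q^{\dim V}$.

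We give each point of $V(k_\nu)$ the mass $Q^{-\dim V}$. This defines $\langle\ ,\ \rangle_V$, the $L^2$-norm $\|\ \|_V$, the $L^s$-norms $\|\ \|_s$, and the operator attached to a kernel. The codimension of $V'\subseteq V$ means $\dim V-\dim V'$. The symbol $\E$ denotes the average over a finite set.

\section{Preliminary discussion on trace functions}

\subsection{Complexity and weights}

All uniformity in $q$ rests on the work of Will Sawin, written up with Forey, Fres\'an and Kowalski.

\begin{facts}[{\cite[\S6]{Sa}}]\label{facts}~\\
(a) Pullbacks and direct images with compact support along bounded morphisms, tensor products, duals and cohomology sheaves of bounded complexes are bounded. The sum of the Betti numbers of a bounded complex is bounded.\\
(b) For a bounded complex on $V$, there is a partition of $V$ into boundedly many bounded smooth connected subvarieties on which its cohomology sheaves are lisse.\\
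(c) A bounded lisse sheaf on a smooth variety has bounded rank, and its irreducible constituents, arithmetic or geometric, are bounded.
\end{facts}

By \cite[3.3, 3.4]{De}, direct images with compact support of mixed sheaves are mixed, $H^i_c$ of a sheaf of weight $0$ has weights at most $i$, and an irreducible mixed lisse sheaf on a smooth variety is pure. Hence, for bounded lisse sheaves $\cF,\cG$ of weight $0$ on a smooth geometrically irreducible $U$, we have over $k_\nu$
\begin{equation}\label{eq-RH}
\langle t_\cF,t_\cG\rangle_U=\mathrm{Tr}\big(\mathrm{Frob}^\nu\mid(\cF\otimes\cG^\vee)_{\mathrm{geom}}\big)+O(Q^{-1/2}),
\end{equation}
where the subscript denotes coinvariants under the geometric fundamental group. The main term is $0$ if $\cF$ and $\cG$ have no common geometric constituent. It is $1$ if $\cF=\cG$ is geometrically irreducible.

We also use Clifford theory in the following form. An irreducible lisse $\cF$ on $U$ is induced from a geometrically irreducible sheaf over some $k_o$, whose $o$ conjugates are geometrically distinct. The trace function of $\cF$ on $U(k_\nu)$ vanishes unless $o\mid\nu$.

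\subsection{From moments to strata}

A \underline{trace system} on $V$ is the collection $S=(S_\nu:V(k_\nu)\to\mathbb{C})_{\nu\geq1}$ of trace functions of a mixed complex. By Facts \ref{facts}, bounded trace systems are stable under sums, differences, products, pullback, summation along fibres and multiplication by $Q^{\pm1}$. They are also stable under complex conjugation: on each stratum, replace every pure constituent by a twist of its dual.

The next lemma is a version of the principle of \cite{Xu}.

\begin{lemma}\label{strata}
Let $S$ be a bounded trace system on $V$ with $\|S_\nu\|_1\ll Q^{-\gamma}$ for all $\nu$. Then $V$ has a partition into boundedly many bounded subvarieties $\Sigma$ such that $|S_1|\ll q^{\operatorname{codim}\Sigma-\gamma}$ on $\Sigma(k)$.
\end{lemma}

\begin{proof}
Take the partition of Facts \ref{facts}(b). A stratum $\Sigma$ with a rational point is geometrically irreducible. On it, write $S=\sum n_it_{\cF_i}$ with nonzero integers $n_i$ and pairwise nonisomorphic irreducible lisse sheaves $\cF_i$. We may assume that the sum is not empty. Let $\omega$ be the largest of their weights. Then $|S_\nu|\ll Q^{\omega/2}$ on $\Sigma$.

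Apply \eqref{eq-RH} to the constituents of weight $\omega$. It expresses $Q^{-\omega}\|S_\nu\|_\Sigma^2$, up to $o(1)$, as a linear combination of $\nu$-th powers of numbers of modulus one. The representation $\cF_i\otimes\cF_{i'}^\vee$ is semisimple. So the eigenvalue $1$ occurs in its geometric coinvariants once if $i=i'$, and not at all otherwise. The Ces\`aro mean of $Q^{-\omega}\|S_\nu\|_\Sigma^2$ is therefore a nonempty sum of squares $n_i^2$, hence at least $1$.

Together with the pointwise bound, this gives $\sum_{\Sigma(k_\nu)}|S_\nu|\gg Q^{\dim\Sigma+\omega/2}$ for infinitely many $\nu$. The hypothesis forces $\omega/2\leq\operatorname{codim}\Sigma-\gamma$.
\end{proof}

\section{Preliminary discussion on algebraic families}

The first two subsections prepare the proof of Theorem \ref{main}. The third is needed only for case (A) of Theorem \ref{curves}. From now on
\[r=n-e,\qquad\theta=1-\frac1{8n^2},\qquad s=\frac{n}{n-1}.\]

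\subsection{Spread sets}

\begin{definition}[spread set]
A nonempty set $A\subseteq W(k)$ is \underline{$L$-spread} if
\[|A\cap W'(k)|\leq q^{-\theta\operatorname{codim}W'}|A|\]
for every subvariety $W'\subseteq W$ of complexity at most $L$.
\end{definition}

\begin{lemma}\label{descent}
Fix $c,D,m$ and a function $\Phi:\mathbb{N}\to\mathbb{N}$. Let $B$ have complexity at most $c$ and dimension at most $D$, and let $A\subseteq B(k)$ have at least $q^{D-m}$ elements. If $q$ is large in terms of the fixed data, there is a bounded geometrically irreducible $W\subseteq B$, of dimension $w$ and complexity $c_W$, such that:\\
(i) $w\geq D-8n^2m$ and $|A\cap W(k)|\gg q^{w-m}$;\\
(ii) $A\cap W(k)$ is $\Phi(c_W)$-spread in $W$.
\end{lemma}

\begin{proof}
The rational points of a bounded variety are covered by boundedly many bounded geometrically irreducible subvarieties, namely the smooth connected strata which have a rational point. So there is such a $W\subseteq B$ with
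\begin{equation}\label{eq-inv}
|A\cap W(k)|\gg q^{D-m-\theta(D-w)}=q^{w-m+(D-w)/(8n^2)}.
\end{equation}
Suppose that (ii) fails for some $W'$. Then $\dim W'<w$. Replace $W$ by a geometrically irreducible subvariety of $W'$ containing a proportion $\gg1$ of $A\cap W'(k)$. This preserves \eqref{eq-inv}. The process stops after at most $D$ steps, so the final $W$ and the final implied constant are bounded.

The second part of (i) follows from \eqref{eq-inv}. Comparing \eqref{eq-inv} with $|W(k)|\ll q^w$ gives $q^{D-w-8n^2m}\ll1$. The exponent is an integer, so it is at most $0$ for large $q$.
\end{proof}

\begin{lemma}\label{product}
Let $\Sigma\subseteq W^j$ be a bounded subvariety. There is a bounded $L$ such that every $L$-spread set $A\subseteq W(k)$ satisfies $|A^j\cap\Sigma(k)|\ll q^{-\theta\operatorname{codim}\Sigma}|A|^j$.
\end{lemma}

\begin{proof}
For $j=1$ this is the definition. In general, split the image of $\Sigma$ in $W^{j-1}$ into boundedly many bounded pieces, over each of which the fibres have a constant codimension $h$ in $W$. Such a piece has codimension at least $\operatorname{codim}\Sigma-h$. Apply the induction hypothesis to the piece, and the definition to the fibres over its rational points.
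\end{proof}

\subsection{Members through given points}

Let $(W,Z,\cK)$ be a bounded test family with $\dim W=w$. For $x=(x_1,\dots,x_j)\in X^j$, let $W_x$ be the set of $b$ such that $Y_b$ contains all the $x_i$. Its expected dimension is $w-jr$. On $X^j(k_\nu)$ put
\[\rho_j(x)=Q^{jr-w}|W_x(k_\nu)|.\]
Let $Z_j$ be the $j$-fold fibre power of $Z$ over $W$. It has dimension $w+je$.

\begin{lemma}\label{excess}
Assume $\beta<w-nj$.\\
(i) If $(b,x)$ is a point of $Z_j$ with $\trdeg_k k(b,x)=w+je-\gamma$, then
\[\trdeg_{k(x)}k(b,x)\leq w-jr+\gamma r.\]
(ii) The inverse image in $Z_j$ of a proper closed subset of $X^j$ has dimension less than $w+je$.\\
(iii) $\|\rho_j\|_s\ll1$ for all $\nu$.
\end{lemma}

\begin{proof}
(i) This is trivial if $\gamma\geq j$, so let $\gamma<j$. Put $F_i=k(x_1,\dots,x_i)$, and
\[d_i=\trdeg(F_i/F_{i-1}),\qquad e_i=\trdeg(F_i(b)/F_{i-1}(b)).\]
Then $e_i\leq e$ and $e_i\leq d_i\leq n$. Moreover
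\begin{gather*}
\gamma=(w-\trdeg_kk(b))+\sum_i(e-e_i),\\
\trdeg(F_i(b)/F_i)=\trdeg_kk(b)-\sum_{i'\leq i}(d_{i'}-e_{i'}).
\end{gather*}
Since $d_i-e_i\leq r+(e-e_i)$, we get $\trdeg(F_i(b)/F_i)\geq w-\gamma-jr\geq w-nj>\beta$ for every $i\geq0$.

Suppose $e_i=e$. Then $x_i$ is the generic point of $Y_b$ over $F_{i-1}(b)$. So the closure $X'$ of $x_i$ in $X_{F_{i-1}}$ contains $Y_b$. As $b$ has transcendence degree greater than $\beta$ over $F_{i-1}$, we must have $X'=X_{F_{i-1}}$. Thus $d_i-e_i=r$. This happens for at least $j-\gamma$ indices, and $d_i-e_i\geq0$ for the others. This proves (i).

(ii) For $\gamma=0$, part (i) gives $\trdeg_kk(x)\geq jn$. So $x$ is the generic point of $X^j$.

(iii) Let $\Gamma$ be the bounded constructible set where $W_x$ is nonempty of dimension $w-jr+a$. Take a point $x\in\Gamma$ of transcendence degree $\dim\Gamma$, and the generic point $b$ of a largest component of $W_x$. For this pair $\gamma=\operatorname{codim}\Gamma-a$. By (i), $a\leq r\gamma\leq(n-1)\gamma$. The contribution of $\Gamma$ to $\|\rho_j\|_s^s$ is
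\[\ll Q^{sa-\operatorname{codim}\Gamma}=Q^{a/(n-1)-\gamma}\leq1.\qedhere\]
\end{proof}

\subsection{Moduli of covers}

The local step in the next proof is the classical one used by Krasner (\cite{Kr}) to count extensions of local fields.

\begin{lemma}\label{moduli}
Let $\Omega\subseteq\Omega'$ be algebraically closed fields, and $\overline{Y}$ a smooth connected projective curve over $\Omega$. A $G$-torsor over $\Omega'(\overline{Y})$ whose discriminant has degree at most $\delta$ is defined over an algebraically closed field $\Omega_0$, with $\Omega\subseteq\Omega_0\subseteq\Omega'$ and $\trdeg(\Omega_0/\Omega)\leq3\delta$.
\end{lemma}

\begin{proof}
There are at most $\delta$ branch points. Adjoin their coordinates to $\Omega$, and choose at each of them a local parameter $z$ which is a rational function defined over the resulting field.

Consider a factor $E$ of degree $a\geq2$ of the completed algebra at a branch point. Let $\delta_E\geq a-1$ be its discriminant exponent, $v$ its normalised valuation, and $\varpi$ a uniformiser. The minimal polynomial $P$ of $\varpi$ over $\Omega'[[z]]$ is Eisenstein, and $v(P'(\varpi))=\delta_E$. Truncate its coefficients modulo $z^N$, where $N=\lfloor2\delta_E/a\rfloor+1\geq2$. The result $P_E$ is Eisenstein, and
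\[v(P_E(\varpi))\geq aN>2\delta_E,\qquad v(P_E'(\varpi))=\delta_E.\]
By Hensel's lemma $P_E$ has a root in $E$, and this root generates $E$. The polynomial $P_E$ involves $a(N-1)\leq2\delta_E$ elements of $\Omega'$. Adjoin these for all $E$, and let $\Omega_0$ be the algebraic closure of the field obtained. Since $\sum\delta_E\leq\delta$, its transcendence degree is at most $3\delta$.

Let $Y_1\to\overline{Y}_{\Omega_0}$ be the smooth projective curve whose function field is the splitting field of the separable polynomials $P_E$. The pullback of the torsor to $Y_{1,\Omega'}$ is everywhere unramified. The fundamental group of a proper curve is unchanged by the extension $\Omega'/\Omega_0$ (\cite[X 1.8]{SGA1}). So the torsor is split by the base change of a finite Galois extension of $\Omega_0(\overline{Y})$. It is then given by a homomorphism from the group of this extension to $G$, and it descends to $\Omega_0$.
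\end{proof}

\section{The gluing theorem}

In the first two subsections $(W,Z,\cK)$ is a bounded test family with $\dim W=w$, and $q$ exceeds a bounded threshold. Write $t=t_\cK$, extended by zero to $W\times X$. Over each $k_\nu$ consider the kernel
\[T(b,x)=Q^r\,\overline{t(b,x)}.\]
The corresponding operator is $Tf(b)=\langle f,t_{\cK_b}\rangle_{Y_b}$.

\subsection{A spectral gap}

\begin{proposition}\label{gap}
Assume $\beta<w-2n$. There are a bounded dense open $X^\circ\subseteq X$ and, for each $\nu$, a set $\cS_\nu$ of boundedly many bounded global sheaves over $k_\nu$, all with domain $X^\circ$, such that:\\
(i) the kernels $P(x,x')=\sum_{\cH\in\cS_\nu}t_\cH(x)\overline{t_\cH(x')}$ form a bounded trace system;\\
(ii) the operator $T'=T(1-P)$, from functions on $X^\circ(k_\nu)$ to functions on $W(k_\nu)$, has norm $O(Q^{-1/(4n)})$ from $L^s$ to $L^s$.

If $\cK$ is a summand of $\pi_*\Ql$, with $\pi$ finite \'etale of bounded degree, the members of $\cS_1$ have monodromy groups of bounded order.
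\end{proposition}

\begin{proof}
\underline{Step 1: the kernel of $T^*T$.} This kernel is
\[N(x,x')=Q^{2r-w}\sum_{b\in W_{(x,x')}(k_\nu)}t(b,x)\overline{t(b,x')}.\]
Let $\psi:Z_2\to X^2$ be the projection, and let $\cK_1,\cK_2$ be the two pullbacks of $\cK$ to $Z_2$. Choose a bounded dense open $U\subseteq X^2$ over which the fibres of $\psi$ have dimension at most $w-2r$ and the sheaf
\[\cM=R^{2(w-2r)}\psi_!(\cK_1\otimes\cK_2^\vee)(w-2r)\]
is lisse. Its stalks on $U$ are sums of coinvariants over the components of dimension $w-2r$ of the fibres. So $\cM|_U$ is pure of weight $0$, and $N=t_\cM+O(Q^{-1/2})$ on $U$.

By Lemma \ref{excess}(ii), $\psi^{-1}(X^2-U)$ has dimension at most $w+2e-1$. Choose $X^\circ$ so that its fibres over the points of $X^\circ$, for both projections to $X$, have dimension at most $w+2e-1-n$. On $X^\circ\times X^\circ$, the part of $|N|$ outside $U$ then has row and column integrals
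\[\ll Q^{-n}\,Q^{2r-w}\,Q^{w+2e-1-n}=Q^{-1}.\]
By the Schur test its $L^2$ operator norm is $O(Q^{-1})$. Let $\cM_i$ be the irreducible constituents of $\cM|_U$, with multiplicity, and let $M_i$ be the operator with kernel $t_{\cM_i}$. We have shown that on $L^2(X^\circ(k_\nu))$
\begin{equation}\label{eq-TT}
T^*T=\sum_iM_i+O(Q^{-1/2}).
\end{equation}
This remains true when $X^\circ$ is shrunk.

\medskip
\underline{Step 2: two kinds of constituents.} Write $\cM_{i,x'}$ for the restriction of $\cM_i$ to $U_{x'}=\{x:(x,x')\in U\}$. Let $\cG_i$ be the sheaf on $X^2$, obtained as a direct image with compact support, whose stalk at $(x',x'')$ is
\[H^{2n}_c\big(U_{x'}\cap U_{x''},\ \cM_{i,x'}\otimes\cM_{i,x''}^\vee\big)(n).\]
It is lisse on a bounded dense open of $X^2$.

Suppose first that it is zero there. By \eqref{eq-RH}, the kernel of $M_i^*M_i$ on $X^2$ is $O(Q^{-1/2})$ on this open. It is $O(1)$ on the complement, which has mass $O(Q^{-1})$. So the Hilbert--Schmidt norm of $M_i^*M_i$ is $O(Q^{-1/2})$, and
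\begin{equation}\label{eq-first}
\|M_i\|\ll Q^{-1/4}.
\end{equation}

Suppose now that it is nonzero there. As $q$ is large, the Lang--Weil estimate gives $x_0\in X(k)$ such that $X\times\{x_0\}$ meets this open, say in $X_i\times\{x_0\}$. Put $\cF_i=\cM_{i,x_0}$ and $\cG_i'=\cG_i|_{X_i\times\{x_0\}}$. The projection of $U\cap(U_{x_0}\times X_i)$ to $X_i$ is smooth of relative dimension $n$. Base change and relative duality give a map
\[\cM_i\otimes\mathrm{pr}_1^*\cF_i^\vee\to\mathrm{pr}_2^*\cG_i'\]
on this open, which on each geometric fibre is the projection to the coinvariants. Hence there is a nonzero map $\cM_i\to\cF_i\boxtimes\cG_i'$. It is injective, since $\cM_i$ is irreducible. Therefore, for every closed point $x'\in X_i$, all geometric constituents of $\cM_{i,x'}$ occur in $\cF_i$. Shrink $X^\circ$ so that it lies in $U_{x_0}\cap X_i$, for each $i$ of this second kind.

\medskip
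\underline{Step 3: the projector.} For each Frobenius orbit of geometric constituents of the $\cF_i$, choose one arithmetic constituent in which it occurs. This constituent is induced from a geometrically irreducible $\cH_0$ over some $k_o$, of weight $0$. Let $\cS_\nu$ consist of the conjugates of those $\cH_0$ for which $o\mid\nu$, viewed over $k_\nu$. Then $P$ is the trace system of the direct sum of the sheaves induced from the $\cH_0\boxtimes\cH_0^\vee$. This proves (i).

The operator $P$ is self-adjoint of bounded norm. By \eqref{eq-RH}, $Pt_\cH=t_\cH+O(Q^{-1/2})$ for $\cH\in\cS_\nu$. Let $i$ be of the second kind and $x'\in X^\circ(k_\nu)$. A constituent of $\cM_{i,x'}$ over $k_\nu$ either has zero trace function on $k_\nu$-points, or is a twist of weight $0$ of a member of $\cS_\nu$. So, outside a set of mass $O(Q^{-1})$, the function $t_{\cM_i}(\cdot,x')$ is a combination of these $t_\cH$ with bounded coefficients. Its image under $1-P$ has $L^2$-norm $O(Q^{-1/2})$. Taking the Hilbert--Schmidt norm, we obtain $\|(1-P)M_i\|\ll Q^{-1/2}$. With \eqref{eq-TT} and \eqref{eq-first}, this gives
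\[\|T'\|_{L^2\to L^2}^2=\|(1-P)T^*T(1-P)\|\ll Q^{-1/4}.\]

\medskip
\underline{Step 4: interpolation.} The kernel of $TP$ is $O(1)$, so
\begin{equation}\label{eq-point}
|T'(b,x)|\ll Q^r1_Z(b,x)+1.
\end{equation}
We may assume from the start that $\dim W_x\leq w-r$ for $x\in X^\circ$. Then \eqref{eq-point} shows that $T'$ has bounded norm from $L^1$ to $L^1$. Since $1/s=(1-2/n)+(2/n)/2$, the Riesz--Thorin theorem gives (ii).

For the last assertion, let $\pi:Z'\to Z$ be the cover. The generic stalk of $\cM$ is a summand of the permutation representation on the components of dimension $w-2r$ of the geometric generic fibre of $Z'\times_WZ'\to X^2$. The number of these components is bounded. So $\cM|_U$ has monodromy of bounded order, and so do the $\cF_i$ and their constituents.
\end{proof}

\subsection{A complete sum in many variables}

Let $j$ be a bounded even positive integer. With $T'$ as above, put
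\begin{gather*}
K(a,b)=Q^{-n}\sum_{x\in X^\circ(k_\nu)}T'(a,x)\overline{T'(b,x)},\\
S_\nu(a_1,\dots,a_j)=Q^{-w}\sum_{b\in W(k_\nu)}\ \prod_{i\leq j/2}K(a_i,b)\prod_{i>j/2}\overline{K(a_i,b)}.
\end{gather*}
By Proposition \ref{gap}(i), $S$ is a bounded trace system on $W^j$.

\begin{proposition}\label{moment}
Let $j=16nm$ and assume $\beta<w-nj$. There is a bounded $L$ such that every $L$-spread set $A\subseteq W(k)$ satisfies
\[\E_{a\in A^j}|S_1(a)|\ll q^{-2m}.\]
\end{proposition}

\begin{proof}
Define a function on $X^\circ(k_\nu)^j$ by
\[R(x)=Q^{-w}\sum_{b\in W(k_\nu)}\ \prod_{i\leq j/2}\overline{T'(b,x_i)}\prod_{i>j/2}T'(b,x_i).\]
By \eqref{eq-point}, $|R(x)|\ll1+\sum_I\rho_{|I|}((x_i)_{i\in I})$, where $I$ runs over the nonempty subsets of $\{1,\dots,j\}$. So $\|R\|_s\ll1$ by Lemma \ref{excess}(iii).

The function $S_\nu$ is obtained from $R$ by applying $T'$, or its complex conjugate, in each of the $j$ variables. By Proposition \ref{gap}(ii) and Fubini's theorem, each application multiplies the $L^s$-norm by $O(Q^{-1/(4n)})$. Hence, for all $\nu$,
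\[\|S_\nu\|_1\ll\|S_\nu\|_s\ll Q^{-j/(4n)}=Q^{-4m}.\]

Let $\Sigma$ be a stratum given by Lemma \ref{strata}, of codimension $h$. On it $|S_1|\ll q^{h-4m}$. On the other hand \eqref{eq-point} gives $|K|\ll q^r$, so $|S_1|\ll q^{rj}$ everywhere. Take the geometric mean of these two bounds with weights $\theta$ and $1-\theta$, and apply Lemma \ref{product}. The contribution of $\Sigma$ to the average is
\[\ll q^{-\theta h}\,q^{\theta(h-4m)+(1-\theta)rj}=q^{-4m+(4m+rj)/(8n^2)}.\]
Finally, $4m+rj\leq4m+16n(n-1)m\leq16n^2m$.
\end{proof}

\subsection{The exceptional set}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
The left side of \eqref{eq-main} is bounded. So, by enlarging $C$, we may assume that $q$ exceeds any given bounded threshold. Put $j=16nm$.

The restriction of the test family to a subvariety $W\subseteq B$ has confinement dimension at most $\beta$. Its complexity is bounded in terms of $c$ and the complexity $c_W$ of $W$. Choose $\Phi$ so that $\Phi(c_W)$ is at least the number $L$ of Proposition \ref{moment}, and at least the complexity of the locally closed pieces of
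\[W^\sharp=\{b\in W:Y_b\cap X^\circ=\emptyset\}.\]
This function depends only on $c,D,m$. In particular, none of the implied constants below depends on $C$ or $f$.

Suppose that \eqref{eq-main} fails at more than $q^{D-m}$ points. Lemma \ref{descent} gives a bounded $W$ with
\[w\geq D-8n^2m>\beta+nj,\]
and a $\Phi(c_W)$-spread set $A_0\subseteq W(k)$ of such points, with $|A_0|\gg q^{w-m}$. Propositions \ref{gap} and \ref{moment} apply to $W$. As $\dim W^\sharp\leq\beta<w$, the set $A=A_0-W^\sharp$ contains at least half of $A_0$. Therefore
\begin{equation}\label{eq-A}
|A|\gg q^{w-m},\qquad\E_{a\in A^j}|S_1(a)|\ll q^{-2m}.
\end{equation}

Work over $k$ and restrict $f$ to $X^\circ(k)$. For $b\in A$, the set $Y_b-X^\circ$ has dimension less than $e$, so $Tf(b)=\langle f,t_{\cK_b}\rangle_{Y_b}+O(q^{-1})$. We also have
\[TPf(b)=\sum_{\cH\in\cS_1}\langle f,t_\cH\rangle_X\cdot Tt_\cH(b).\]
Take $C$ larger than the bound for the complexity of these $\cH$. If $\cH$ is linked with $\cK_b$, its term is $O(\mu_C(f;\cK_b))$. If not, its term is $O(q^{-1/2})$, by \eqref{eq-RH} on the smooth locus of $Y_b\cap X^\circ$. Since \eqref{eq-main} fails at $b$, we obtain for $C$ large enough
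\[|T'f(b)|\geq\eta:=\tfrac12Cq^{-1/(32n)}\qquad(b\in A).\]

Choose $u_a$ of modulus one with $u_aT'f(a)=|T'f(a)|$, and put $F(x)=\E_{a\in A}u_aT'(a,x)$. Then $\eta\leq q^{-n}\sum_xF(x)f(x)\ll\|F\|_2$. So
\[\eta^2\ll\E_{a,b\in A}u_a\overline{u_b}K(a,b)\leq\E_{b\in A}\Big|\E_{a\in A}u_aK(a,b)\Big|.\]
Apply H\"older's inequality, extend the sum over $b$ to $W(k)$, and expand the $j$-th power. By \eqref{eq-A},
\[\eta^{2j}\ll\frac1{|A|}\sum_{b\in W(k)}\Big|\E_{a\in A}u_aK(a,b)\Big|^j\leq\frac{q^w}{|A|}\E_{a\in A^j}|S_1(a)|\ll q^{-m}.\]
Thus $\eta\ll q^{-m/(2j)}=q^{-1/(32n)}$, which is false for large $C$.

Only the members of $\cS_1$ were used in this argument. So the last assertion of the theorem follows from that of Proposition \ref{gap}.
\end{proof}

\section{Complete intersection curves}

In this section $X=\mathbb{A}^n$ and $M=\binom{n+d}{n}$, so that $\dim\cC=(n-1)M$. The curves $\overline{Y}_\bg$ are geometrically connected, of degree $d^{n-1}$ and of a fixed genus $g$. We use two standard properties of complete intersections. The polynomials of degree at most $d$ vanishing on $Y_\bg$ are spanned by the $g_i$. Every section of $\cO(\lambda)$ on $\overline{Y}_\bg$ comes from a polynomial of degree at most $\lambda$, and the kernel of this restriction map has dimension independent of $\bg$.

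\subsection{Mobility}

\begin{lemma}\label{ci}
The family of curves $(Y_\bg)_{\bg\in\cC}$ has confinement dimension at most $\dim\cC-M+n-1$.
\end{lemma}

\begin{proof}
Let $X'\subsetneq\mathbb{A}^n_\Omega$ be closed, with $\Omega$ algebraically closed. Let $\bg$ be a point over a larger algebraically closed field such that $Y_\bg\subseteq X'$. Write $\Omega_i$ for the algebraic closure of $\Omega(g_1,\dots,g_{i-1})$.

Start with an irreducible hypersurface $\Gamma_1\supseteq Y_\bg$ defined over $\Omega_1=\Omega$. Suppose that $\Gamma_i\supseteq Y_\bg$ is irreducible of codimension $i$ and defined over $\Omega_i$. If $g_i$ does not vanish on $\Gamma_i$, let $\Gamma_{i+1}$ be a component of $\Gamma_i\cap\{g_i=0\}$ containing $Y_\bg$. As $Y_\bg$ is a curve, we reach an $i\leq n-1$ such that $g_i$ vanishes on $\Gamma_i$.

The polynomials of degree at most $d$ vanishing on $\Gamma_i$ form a vector space defined over $\Omega_i$. They vanish on $Y_\bg$, so its dimension is at most $n-1$. Hence $g_i$ has transcendence degree at most $n-1$ over $\Omega_i$, and $\bg$ has transcendence degree at most $(n-2)M+n-1$ over $\Omega$.
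\end{proof}

\subsection{Covers and rational functions}\label{sec-param}

Fix the exact degree $\delta'\leq\delta$ of the discriminant or of $\varphi$ in Definition \ref{def-adm}. In case (A), fix also the representation of $G$. There are boundedly many such choices.

\begin{lemma}\label{param}
For $q$ large, there are a bounded integer $h$ and a bounded constructible set $B\to\cC$, whose locally closed pieces carry bounded test families, such that:\\
(i) if $b$ lies over $\bg$, then $Y_b$ is a dense open of $Y_\bg$;\\
(ii) every admissible sheaf on $Y_\bg$ with the fixed data restricts to $\cK_b$ for $\gg q^h$ points $b\in B(k)$ over $\bg$;\\
(iii) the fibres of $B\to\cC$ have dimension at most $h+3\delta$.

In case (A), $\cK$ is a summand of $\pi_*\Ql$ for a $G$-torsor $\pi$.
\end{lemma}

\begin{proof}
(A) Let $G$ act on $V=\operatorname{Spec}\mathbb{Z}[y_\sigma]_{\sigma\in G}$ by translating the indices. It acts freely on the open $V^\circ$ where the coordinates are distinct. The invariant ring is spanned by orbit sums, so its formation commutes with base change. Choose homogeneous generators $F_i$ of degrees $d_i$. They embed $V/G$ in an affine space. Put $\lambda=2|G|g+\delta+2$.

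Let $B$ consist of the pairs $(\bg,a)$, where $a=(a_i)$ is a tuple of polynomials with $\deg a_i\leq d_i\lambda$, subject to the following conditions. The tuple $a$ maps $Y_\bg$ into $V/G$, the image meets $V^\circ/G$, and the pullback of the torsor $V^\circ\to V^\circ/G$ has discriminant of degree $\delta'$ on $\overline{Y}_\bg$. These conditions are constructible over $\mathbb{Z}$. For the last one, note that the degree is determined by the Euler characteristic of the structure sheaf of the normalised cover. This is generically constant on any integral base, as one sees by normalising the geometric generic fibre and spreading out. So $B$ is bounded. Let $Y_b=a^{-1}(V^\circ/G)\subseteq Y_\bg$, and let $\cK$ be the pullback of the sheaf attached to the fixed representation. It is bounded by Facts \ref{facts}.

Let $\pi:Y'\to\overline{Y}_\bg$ be the normalised cover attached to a torsor with discriminant of degree $\delta'$. By the Riemann--Hurwitz formula and the choice of $\lambda$, we have $H^1(Y',\pi^*\cO(\lambda-1))=0$. So $\pi_*\pi^*\cO(\lambda)$ is globally generated and has no $H^1$. Its space of sections has dimension
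\[h_0=|G|(\lambda d^{n-1}+1-g)-\delta'/2.\]
By global generation, a section $y$ has distinct conjugates at all generic points of $Y'$ unless it lies in one of boundedly many proper linear subspaces. Such a $y$ gives sections $F_i((\sigma y)_\sigma)$ of $\cO(d_i\lambda)$, and every tuple $a$ of polynomials lifting them defines the given torsor. The lifts form an affine space of a fixed dimension $h_1$. Two sections $y$ giving the same $a$ differ by an automorphism of the torsor, and there are at most $|G|$ of these. This proves (ii), with $h=h_0+h_1$.

Conversely, every $(\bg,a)\in B$ arises in this way. Indeed, the coordinates $y_\sigma$ on the pulled back torsor are roots of a monic polynomial whose $i$-th coefficient is a section of $\cO(i\lambda)$. So they are sections of $\pi^*\cO(\lambda)$. Now let $\bg$ be defined over an algebraically closed $\Omega$. By Lemma \ref{moduli}, the torsor is defined over a field of transcendence degree at most $3\delta$ over $\Omega$. The section $y$ needs $h_0$ further coordinates, and the lift $a$ needs $h_1$. This proves (iii).

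(B) Put $\lambda=2g+\delta$. Let $B$ consist of the triples $(\bg,u,u')$, where $u,u'$ are polynomials of degree at most $\lambda$ such that $u/u'$ is a nonconstant function of degree $\delta'$ on $Y_\bg$. This is again constructible over $\mathbb{Z}$. Let $Y_b$ be the locus where $u'\neq0$ and $u/u'$ lies in the domain of $\cK_0$, and put $\cK=(u/u')^*\cK_0$.

For a given $\varphi$, the denominator $u'$ may be any lift of a nonzero section of $\cO(\lambda)$ vanishing on the polar divisor of $\varphi$, and $u$ may be any lift of $\varphi u'$. By Riemann--Roch, these pairs form the complement of a proper linear subspace in a vector space of a fixed dimension $h$. This gives (ii). The function $\varphi$ is determined by its zeros, its poles and a scalar. Since $2\delta+1\leq3\delta$, we get (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
As before, we may assume that $q$ is large. Take $B$ as in Lemma \ref{param}, and put
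\[D=\dim\cC+h+3\delta,\qquad m=5\delta.\]
Then $\dim B\leq D$. By Lemma \ref{ci} and Lemma \ref{param}(i), (iii), the confinement dimension of each piece of $B$ satisfies
\[D-\beta\geq M-n+1>120n^2\delta=24n^2m.\]
By Theorem \ref{main}, inequality \eqref{eq-main} fails at only $O(q^{\dim\cC+h-2\delta})$ points of $B(k)$.

Replacing $Y_b$ by $Y_\bg$ changes a correlation by $O(q^{-1})$, and does not change which global sheaves are linked. Enlarge $C$ to absorb this error. If the inequality of the theorem then fails for an admissible sheaf on $Y_\bg$, all of its $\gg q^h$ parameters are exceptional. So it fails for $O(q^{\dim\cC-2\delta})$ points $\bg$. After summing over $\delta'$ and the representations, this is at most $q^{\dim\cC-\delta}$ for large $q$.
\end{proof}

\subsection{Recovering the function}\label{sec-recover}

\begin{proof}[Proof of Corollary \ref{glue}]
Here $o(1)$ refers to $q\to\infty$ with the other constants fixed. Put $\sigma=\tau^2/(2C)$. Consider the global sheaves of complexity at most $C$ with $|\langle f,t_\cH\rangle|\geq\sigma$. If $\cH_1,\dots,\cH_L$ are among them and are pairwise geometrically nonisomorphic on dense opens, then \eqref{eq-RH} and the Cauchy--Schwarz inequality give
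\[(L\sigma)^2\leq L+O(L^2q^{-1/2}).\]
So $L\leq2\sigma^{-2}$ for large $q$. Take a maximal such list, and put
\[f_0=\sum_i\langle f,t_{\cH_i}\rangle t_{\cH_i},\qquad f_1=f-f_0.\]
The function $f_1$ is bounded in terms of $C$ and $\tau$. By \eqref{eq-RH}, its correlation with a global sheaf of complexity at most $C$ is $o(1)$ if this sheaf is geometrically isomorphic to some $\cH_i$, and at most $\sigma+o(1)$ otherwise. In particular, $\|f_1\|_X^2=\langle f_1,f\rangle_X+o(1)$.

Apply Theorem \ref{curves} to a scalar multiple of $f_1$. For all but $q^{\dim\cC-1}$ points $\bg$, every admissible $\cK$ satisfies $|\langle f_1,t_\cK\rangle_{Y_\bg}|\leq C\sigma+o(1)$.

For a uniformly random tuple $\bg$ of polynomials of degree at most $d$, the events $\bg(x)=0$ $(x\in k^n)$ are pairwise independent, each of probability $q^{1-n}$. By Chebyshev's inequality, the integral of a bounded function over $Y_\bg$ is within $q^{-1/6}$ of its integral over $X$, for all but $O(q^{\dim\cC-2/3})$ tuples. Use this for $f_1\overline{f}$ and $|f_1|^2$.

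For large $q$, some curve $Y$ in the hypothesis avoids all these exceptional sets. On it,
\begin{align*}
\|f_1\|_X^2=\langle f_1,f\rangle_Y+o(1)&\leq|\langle f_1,t_\cK\rangle_Y|+\varepsilon\|f_1\|_Y+o(1)\\
&\leq\tfrac12\tau^2+\varepsilon\|f_1\|_X+o(1).
\end{align*}
Thus $\|f_1\|_X^2\leq\tau^2+\varepsilon\|f_1\|_X$ for large $q$, and $\|f_1\|_X\leq\varepsilon+\tau$.
\end{proof}

Our use of H\"older's inequality needs the mobility to be large compared with the number of moduli. We do not know whether the conclusion needs this. The simplest case left open is the following.

\begin{question}
Fix $\delta$. Suppose that $f:\mathbb{F}_p^2\to\{\pm1\}$ agrees on every line, away from $o(p)$ points, with the Legendre symbol of a polynomial of degree at most $\delta$. Does $f$ agree, away from $o(p^2)$ points, with the Legendre symbol of a polynomial of bounded degree in two variables?
\end{question}

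\end{document}
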